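\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Characterization of Littlewood--Paley decompositions]
{Characterization of Littlewood--Paley decompositions and inclusion relations between Wiener amalgam type and Lebesgue spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every decomposition $\cQ$ of the frequency space defines Triebel--Lizorkin type spaces $W_{p,q}^{\cQ}$, which are the Wiener amalgam spaces when $\cQ$ is uniform. We determine all decompositions of the line into intervals, and all admissible decompositions of $\R^n$ into cubes, for which $W_{p,2}^{\cQ}=L_p$. This identity holds for one $p\neq2$ if and only if it holds for all $1<p<\infty$, and if and only if $\cQ$ does not separate the vertices of parallelepipeds of arbitrarily large dimension. In particular, the Littlewood--Paley property $\mathrm{LP}(p)$ of a closed null set does not depend on $p\neq 2$. We also characterize the singular sets for which the Mikhlin multiplier theorem is valid, and show that Littlewood--Paley sets have dimension zero.
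\end{abstract}

\maketitle

\section{INTRODUCTION}
The Wiener amalgam space $W_{p,q}$ and the Triebel--Lizorkin space $F_{p,q}$ come from the same construction: a function is cut into frequency pieces, and the pieces are measured in $L_p(l_q)$. The first space uses unit cubes and the second uses dyadic ones, see \cite{Triebel}. Sharp inclusion relations between Wiener amalgam and classical spaces were found by Cunanan, Kobayashi and Sugimoto \cite{CKS}, by Guo, Wu, Yang and Zhao \cite{GWYZ}, and by Lu \cite{Lu}. For Besov type spaces there is an embedding theory for general decompositions \cite{FG,Voigt}. Here we consider general decompositions on the Triebel--Lizorkin side, and ask which feature of a decomposition decides whether it describes $L_p$.

By a \emph{decomposition} we mean a countable family $\cQ$ of sets with disjoint nonempty interiors, which covers $\R^n$ up to a null set and is of one of the following kinds:
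\begin{enumerate}
\item[(a)] $n=1$, and the members of $\cQ$ are arbitrary intervals;
\item[(b)] $n\geqslant1$, the members are cubes with sides parallel to the axes, and $\cQ$ is \emph{admissible}: for some $\lambda>1$ and $N_0$, each concentric dilate $\lambda Q$ meets at most $N_0$ of the cubes $\lambda Q'$, $Q'\in\cQ$.
\end{enumerate}
For $1<p<\infty$ and $1\leqslant q\leqslant\infty$, put $S_Q=\mathscr F^{-1}\chi_Q\mathscr F$ and
\begin{equation*}
\|f\|_{W_{p,q}^{\cQ}}=\Big\|\Big(\sum_{Q\in\cQ}|S_Qf|^q\Big)^{1/q}\Big\|_{L_p},
\end{equation*}
with a supremum if $q=\infty$. An inclusion between two spaces stands for the corresponding norm inequality on Schwartz functions, and equality stands for both inclusions. For $1<q<\infty$, the uniform decomposition gives $W_{p,q}$ and the dyadic decomposition into cubes gives $F_{p,q}$. Two known results frame our problem.

\medskip
\noindent\textbf{Theorem A} (cf. \cite{CKS,GWYZ}). Let $1<p,q<\infty$. Then $W_{p,q}\subset L_p$ if and only if $q\leqslant p'\wedge2$, and $L_p\subset W_{p,q}$ if and only if $q\geqslant p'\vee2$.

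\medskip
\noindent\textbf{Theorem B} (cf. \cite{RdF} for $n=1$, \cite{Journe} for $n\geqslant2$). For every decomposition $\cQ$ and every $2\leqslant p<\infty$, one has $L_p\subset W_{p,2}^{\cQ}$.
\medskip

By Theorem A, $W_{p,2}=L_p$ only for $p=2$, while $F_{p,2}=L_p$ for all $1<p<\infty$ by the Littlewood--Paley theorem. Two questions arise. For which $\cQ$ is $W_{p,2}^{\cQ}=L_p$? Is there an intermediate decomposition, for which this holds for some $p\neq2$ but not for all?

On the line these are classical questions. A closed null set $E\subset\R$ has \emph{property} $\mathrm{LP}(p)$ if $W_{p,2}^{\cQ}=L_p$ for the family $\cQ$ of its complementary intervals. Sj\"ogren and Sj\"olin \cite{SS} proved that lacunary sets of finite order have $\mathrm{LP}(p)$ for all $p$. Hare and Klemes found arithmetic necessary conditions \cite{HK1} and examples of a different kind \cite{HK2,HK3}, and Lebedev \cite{Lebedev} studied how thick such sets can be. Bakas, Ciccone, Di Plinio, Fraccaroli, Parissis and Vitturi \cite{BCDFPV} showed that the associated square functions and multipliers are governed by inequalities for Fourier series which hold uniformly over all scales. To our knowledge, neither a geometric characterization nor the dependence on $p$ has been determined. We settle both questions.

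An \emph{$m$-parallelepiped} is a set
\begin{equation*}
P=x_0+\{0,v_1\}+\dots+\{0,v_m\}\subset\R^n
\end{equation*}
with nonzero \emph{edges} $v_1,\dots,v_m$. It is \emph{proper} if it has $2^m$ points. We say that $\cQ$ \emph{splits} $P$ if $P$ is proper and its points lie in the interiors of $2^m$ different members of $\cQ$. We say that $\cQ$ has \emph{finite rank} if, for some $m$, it splits no $m$-parallelepiped.

\begin{theorem}\label{thm-main}
For every decomposition $\cQ$, the following are equivalent:
\begin{enumerate}
\item $W_{p,2}^{\cQ}=L_p$ for some $p\in(1,\infty)$, $p\neq2$;
\item $W_{p,2}^{\cQ}=L_p$ for all $p\in(1,\infty)$;
\item $\cQ$ has finite rank.
\end{enumerate}
\end{theorem}

There is a gap in the exponent $q$ as well. Set
\begin{equation*}
\sigma(p)=\log_2\|1+e^{2\pi it}\|_{L_p([0,1])}.
\end{equation*}
This function is strictly increasing, and $\sigma(2)=1/2$.

\begin{theorem}\label{thm-incl}
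Let $\cQ$ be an infinite decomposition, $1<p<\infty$, $1\leqslant q\leqslant\infty$.
\begin{enumerate}
\item If $\cQ$ has finite rank, then $W_{p,q}^{\cQ}\subset L_p$ if and only if $q\leqslant2$, and $L_p\subset W_{p,q}^{\cQ}$ if and only if $q\geqslant2$.
\item Otherwise, $W_{p,q}^{\cQ}\subset L_p$ implies $1/q\geqslant\sigma(p\vee2)$, and $L_p\subset W_{p,q}^{\cQ}$ implies $1/q\leqslant1-\sigma(p'\vee2)$.
\end{enumerate}
\end{theorem}

In \cite[Section 3]{GWYZ}, the inclusions between $W_{p,q}$ and $L_p$ are turned into inequalities for Fourier series. For a general decomposition one such inequality is needed at every scale. For $E\subset\Z^n$ and $2<p<\infty$, let $\Lambda_p(E)$ be the least constant such that
\begin{equation*}
\Big\|\sum_{x\in E}a(x)e^{2\pi ix\cdot t}\Big\|_{L_p(\T^n)}\leqslant\Lambda_p(E)\,\|a\|_{l_2}
\end{equation*}
for all finitely supported $a$. For $j\in\Z$ define $\pi_j:\R^n\to\Z^n$ by $\pi_j\xi=\lfloor2^{-j}\xi\rfloor$, the integer part being taken in each coordinate. We say that a set $\Xi\subset\R^n$ has \emph{finite rank} if, for some $m$, none of the sets $\pi_j\Xi$ contains an $m$-parallelepiped. The core of the paper is the following result.

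\begin{theorem}\label{thm-series}
For every $\Xi\subset\R^n$, the following are equivalent:
\begin{enumerate}
\item $\sup_j\Lambda_p(\pi_j\Xi)<\infty$ for some $p\in(2,\infty)$;
\item $\sup_j\Lambda_p(\pi_j\Xi)<\infty$ for all $p\in(2,\infty)$;
\item $\Xi$ has finite rank.
\end{enumerate}
If no $\pi_j\Xi$ contains an $m$-parallelepiped, the supremum in $(2)$ is bounded in terms of $n$, $p$ and $m$.
\end{theorem}

\begin{remark}
Theorem \ref{thm-series} has no analogue at a single scale. For each $p>2$, Bourgain \cite{Bourgain} constructed $E\subset\Z$ with $\Lambda_p(E)<\infty$ and $\Lambda_r(E)=\infty$ for all $r>p$. Such a set does not contain parallelepipeds of arbitrarily large dimension \cite{FP,Hare}. So at one scale, neither (1) nor (3) implies (2).
\end{remark}

\begin{remark}
Let us separate what is new from what is known. That parallelepipeds are an obstruction is classical, see \cite{FP,Hare,HK1,Lebedev}. The passage from Fourier series inequalities at all scales to square function estimates is due, on the line, to \cite{BCDFPV}. We include short proofs of both steps in the form we need. The new assertion is that parallelepipeds are the \emph{only} obstruction, for every $p$. It rests on Proposition \ref{prop-key}, which is an analytic counterpart of the inductive step $E\mapsto E\cap(E-\delta)$ in the cube lemma of Szemer\'edi \cite{Sz}.
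\end{remark}

We close with two consequences. For a nonempty closed null set $E\subset\R^n$, let $\mathfrak M(E)$ consist of all $\mu\in C^\infty(\R^n\setminus E)$ such that $|\partial^\gamma\mu(\xi)|\leqslant C_\gamma\dist(\xi,E)^{-|\gamma|}$ for every multi-index $\gamma$.

\begin{corollary}[Mikhlin theorem with a singular set]\label{cor-mult}
Let $1<p<\infty$, $p\neq2$. Every $\mu\in\mathfrak M(E)$ is a Fourier multiplier on $L_p(\R^n)$ if and only if $E$ has finite rank.
\end{corollary}

\begin{corollary}[Thickness of Littlewood--Paley sets]\label{cor-dim}\
\begin{enumerate}
\item Let $E\subset\R$ have $\mathrm{LP}(p)$ for some $p\neq2$, and let $\epsilon>0$. For $0<\rho<R$, the part of $E$ in any interval of length $R$ can be covered by $C_\epsilon(R/\rho)^\epsilon$ intervals of length $\rho$. Thus $E$ has Assouad and Hausdorff dimension zero.
\item There is a compact set with $\mathrm{LP}(p)$ for all $1<p<\infty$ which, for small $\rho$, cannot be covered by fewer than $\exp(c\sqrt{\log(1/\rho)})$ intervals of length $\rho$, where $c>0$.
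\end{enumerate}
\end{corollary}

Part (1) should be compared with the bound $2/(p\vee p')$ for the Hausdorff dimension, see \cite{Lebedev}.

Section 2 collects notation and three elementary lemmas. In Section 3 we reduce the problem to Fourier series. Theorem \ref{thm-series} is proved in Section 4, Theorems \ref{thm-main} and \ref{thm-incl} in Section 5, and the corollaries in Section 6.

\section{PRELIMINARIES}
We write $X\lesssim Y$ for $X\leqslant CY$, where $C$ depends only on the fixed parameters, and $X\sim Y$ for $X\lesssim Y\lesssim X$. Put $e(t)=e^{2\pi it}$ and $\T^n=\R^n/\Z^n$. The side length of a cube $Q$ is $\ell(Q)$, and $\cM$ is the uncentered Hardy--Littlewood maximal operator over cubes.

The complement of a nonempty closed set $E\subset\R^n$ is the union of its \emph{Whitney cubes}. These are dyadic cubes with disjoint interiors such that $\dist(\xi,E)\sim\ell(Q)$ for all $\xi\in\frac98Q$, see \cite[Chapter VI]{Stein}. If $E$ is null, they form an admissible decomposition.

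For every decomposition, Plancherel's theorem and H\"older's inequality give
\begin{equation*}
\Big|\int f\bar g\Big|=\Big|\int\sum_QS_Qf\,\overline{S_Qg}\Big|\leqslant\|f\|_{W_{p',q'}^{\cQ}}\|g\|_{W_{p,q}^{\cQ}}.
\end{equation*}
Consequently,
\begin{equation}\label{dual}
L_p\subset W_{p,q}^{\cQ}\quad\Longrightarrow\quad W_{p',q'}^{\cQ}\subset L_{p'}.
\end{equation}

Let $s\geqslant2$ be an integer. For a finitely supported function $a$ on $\Z^n$, write
\begin{equation*}
\check a(t)=\sum_xa(x)e(x\cdot t),\qquad\|a\|_*=\|\check a\|_{L_{2s}(\T^n)},\qquad\|a\|_2=\|a\|_{l_2}.
\end{equation*}
Expanding $|\check a|^{2s}$ shows that $|a|\leqslant b$ implies $\|a\|_*\leqslant\|b\|_*$.

\begin{lemma}[Counting approximate relations]\label{lem-count}
For finitely supported $a_1,\dots,a_{2s}\geqslant0$, any fixed choice of signs and any $R\geqslant0$,
\begin{equation*}
\sum_{|\pm y_1\pm\dots\pm y_{2s}|_\infty\leqslant R}\ \prod_{j=1}^{2s}a_j(y_j)\leqslant(2R+1)^n\prod_{j=1}^{2s}\|a_j\|_*.
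\end{equation*}
\end{lemma}
\begin{proof}
The part of the sum with a given value of $\pm y_1\pm\dots\pm y_{2s}$ is a Fourier coefficient of $\prod_j\check a_j(\pm t)$. Apply H\"older's inequality.
\end{proof}

\begin{lemma}[Extraction of parallelepipeds]\label{lem-extract}
Given $m,N\geqslant1$, there is $m'$ with the following property. Let $P$ be an $m'$-parallelepiped, and let a graph of maximal degree at most $N$ be given on the set $P$. Then $P$ contains an $m$-parallelepiped, no two points of which are adjacent, whose edges satisfy
\begin{equation}\label{dissociate}
c_1v_1+\dots+c_mv_m\neq0\quad\text{for all }c\in\{0,\pm1,\pm2\}^m\setminus\{0\}.
\end{equation}
In particular, this parallelepiped is proper.
\end{lemma}
\begin{proof}
By changing the base point, we may assume that all edges of $P$ are positive in the lexicographic order. The partial sums of any string of edges are then distinct. Put $d=4^mN+1$ and choose $w_1,\dots,w_d$ successively. Given $w_1,\dots,w_i$, there are at most $2\cdot5^i$ vectors $w$ such that $w$ or $2w$ is a combination of them with coefficients in $\{0,\pm1,\pm2\}$. Take a string of $2\cdot5^i+1$ unused edges, and let $w_{i+1}$ be a partial sum which avoids these vectors. For large $m'$ this gives a $d$-parallelepiped in $P$ whose edges satisfy the analogue of \eqref{dissociate}. Identify it with $\{0,1\}^d$.

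Choose a vertex and, independently, an ordered $m$-tuple of distinct coordinates, both uniformly at random. Flipping subsets of these coordinates produces the $2^m$ vertices of a face. Fix two different subsets. Given the first of the two resulting vertices, the second is uniformly distributed over $\binom dk\geqslant d$ vertices, where $1\leqslant k\leqslant m$. So they are adjacent with probability at most $N/d$. Since $4^mN/d<1$, some face has no adjacent vertices.
\end{proof}

\begin{lemma}[Test functions]\label{lem-test}
Let $1<p<\infty$, and let $\varphi\in\mathscr S$ have compact Fourier support and $\|\varphi\|_{L_p}=1$. Let $v_1,\dots,v_m\in\R^n$ be linearly independent over $\mathbb Q$, let $H\in C(\T^m)$, and put
\begin{equation*}
f_\eta(x)=\eta^{n/p}\varphi(\eta x)\,e(x_0\cdot x)\,H(v_1\cdot x,\dots,v_m\cdot x).
\end{equation*}
Then $\|f_\eta\|_{L_p}\to\|H\|_{L_p(\T^m)}$ as $\eta\to0^+$.
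\end{lemma}
\begin{proof}
Approximate $|H|^p$ uniformly by trigonometric polynomials. By the independence of the $v_i$ and the Riemann--Lebesgue lemma for $|\varphi|^p$, only the constant term survives in the limit.
\end{proof}

\section{Reductions by discretization and localization}
We attach a set $\Xi_{\cQ}$ to each decomposition. In case (a) it is the complement of the union of the interiors of the intervals, which is a closed null set. In case (b) it is the set of centers of the cubes.

\begin{proposition}[Discretization]\label{prop-discrete}
If $\cQ$ has finite rank, then so does $\Xi_{\cQ}$.
\end{proposition}
\begin{proof}
Fix $j$, and consider the cubes $C_z=2^j(z+[0,1)^n)$ with $z\in\pi_j\Xi_{\cQ}$. Each $Q\in\cQ$ meets at most $N$ of them, with $N$ independent of $j$ and $Q$. Indeed, in case (a) each $C_z$ meeting $Q$ contains an endpoint of $Q$. In case (b) the claim is clear if $(\lambda-1)\ell(Q)\leqslant2^{j+1}$. Otherwise each $C_z$ meeting $Q$ lies in $\lambda Q$, and $\lambda Q$ contains at most $N_0$ centers.

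For almost every $\theta\in[0,1)^n$, each point $2^j(z+\theta)$, $z\in\Z^n$, lies in the interior of a member of $\cQ$. Fix such a $\theta$, and join two elements of $\pi_j\Xi_{\cQ}$ if their points lie in the same member. This graph has degree at most $N$. If $\pi_j\Xi_{\cQ}$ contains an $m'$-parallelepiped, with $m'=m'(m,N)$ from Lemma \ref{lem-extract}, then $\cQ$ splits an $m$-parallelepiped.
\end{proof}

Fix $\phi\in\mathscr S$ with Fourier support in the unit ball and $|\phi|\geqslant1$ on $[-2,2]^n$. For a cube $I$ with center $c_I$, put $\phi_I(x)=\phi((x-c_I)/\ell(I))$. The decay of $\phi$ gives
\begin{equation}\label{tail}
\frac1{|I|}\int|F\phi_I|^2\lesssim\cM(|F|^2)(x)\quad\text{whenever }\dist(x,I)\lesssim\ell(I).
\end{equation}

\begin{lemma}[Local estimate]\label{lem-local}
Suppose that $\sup_j\Lambda_r(\pi_j\Xi)<\infty$, and fix $C_0>0$. If $\ell(I)=2^{-j}$, and $F\in L_2$ has compact Fourier support within distance $C_02^j$ of $\Xi$, then
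\begin{equation*}
\Big(\frac1{|I|}\int_{3I}|F|^r\Big)^{2/r}\lesssim\frac1{|I|}\int|F\phi_I|^2.
\end{equation*}
\end{lemma}
\begin{proof}
By dilation we may take $j=0$. The Fourier support of $G=F\phi_I$ lies in $Z+[0,1)^n$, where $Z\subset\Z^n$ is a union of boundedly many translates of $\pi_0\Xi$. Thus $\Lambda_r(Z)\lesssim1$, and
\begin{equation*}
G(x)=\int_{[0,1)^n}e(\theta\cdot x)\sum_{z\in Z}\widehat G(z+\theta)e(z\cdot x)\,d\theta.
\end{equation*}
By Minkowski's inequality,
\begin{equation*}
\|G\|_{L_r(3I)}\lesssim\int_{[0,1)^n}\Big(\sum_z|\widehat G(z+\theta)|^2\Big)^{1/2}d\theta\leqslant\|G\|_{L_2}.\qedhere
\end{equation*}
\end{proof}

The next proof uses a good-$\lambda$ argument of the type found in \cite{Shen,AM}.

\begin{proposition}[Localization]\label{prop-local}
Suppose that $\sup_j\Lambda_r(\pi_j\Xi)<\infty$ for all $2<r<\infty$. Let $\mathcal R$ be an admissible decomposition with $\dist(Q,\Xi)\lesssim\ell(Q)$ for $Q\in\mathcal R$. Let $\cQ$ be a decomposition each member of which is, up to a null set, a union of cubes of $\mathcal R$. Then $W_{p,2}^{\cQ}=L_p$ for all $1<p<\infty$.
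\end{proposition}
\begin{proof}
Let $2<p<r<\infty$. Consider a finite sum $F=\sum_{Q\in\mathcal R}f_Q$, where $f_Q\in L_2$ has Fourier support in $\overline Q$, and put $g=(\sum|f_Q|^2)^{1/2}$. We first prove that
\begin{equation}\label{reverse}
\|F\|_{L_p}\lesssim\|g\|_{L_p}.
\end{equation}
Put $u=\cM(|F|^2)$, which belongs to $L_{p/2}$. Let $t>0$ and $0<\gamma<1$. Let $I$ be a Whitney cube of the open set $\{u>t\}$ containing a point where $\cM(g^2)\leqslant\gamma t$, and write $\ell(I)=2^{-j}$. Split $F=F_1+F_2$, where $F_1$ collects the terms with $(\lambda-1)\ell(Q)>2^{j+1}$. For these terms, $f_Q\phi_I$ has Fourier support in $\lambda Q$. Bounded overlap and \eqref{tail} give
\begin{equation*}
\int|F_1\phi_I|^2\lesssim\int|g\phi_I|^2\lesssim\gamma t|I|.
\end{equation*}
There is a point within distance $C\ell(I)$ of $I$ where $u\leqslant t$. Hence $\int|F\phi_I|^2\lesssim t|I|$, and the same bound follows for $F_2$. Lemma \ref{lem-local} applies to $F_2$ and yields $\int_{3I}|F_2|^r\lesssim t^{r/2}|I|$. The same nearby point shows that $\cM(|F|^2\chi_{\R^n\setminus3I})\lesssim t$ on $I$. So for all large $A$, the maximal theorem gives
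\begin{equation*}
|I\cap\{u>At\}|\leqslant\sum_{i=1}^2\big|\{\cM(|F_i|^2\chi_{3I})>At/8\}\big|\lesssim(\gamma A^{-1}+A^{-r/2})|I|.
\end{equation*}
Summing over $I$, we obtain
\begin{equation*}
|\{u>At\}|\leqslant C(\gamma A^{-1}+A^{-r/2})|\{u>t\}|+|\{\cM(g^2)>\gamma t\}|.
\end{equation*}
Choose $A$ and then $\gamma$ so that $CA^{p/2}(\gamma A^{-1}+A^{-r/2})\leqslant1/2$, and integrate against $t^{p/2-1}dt$. This gives $\|u\|_{L_{p/2}}\lesssim\|\cM(g^2)\|_{L_{p/2}}$, and \eqref{reverse} follows.

By \eqref{reverse} and Theorem B,
\begin{equation*}
\Big\|\sum_{Q\in\mathcal R}\omega_QS_Qf\Big\|_{L_p}\lesssim\|f\|_{L_p}
\end{equation*}
for all finitely supported $\omega$ with $|\omega_Q|\leqslant1$. Convergence in $L_2$ and Fatou's lemma remove the restriction on the support. Duality and Plancherel's theorem extend the estimate to all $1<p<\infty$. Now give independent random signs to the members of $\cQ$, and let $\omega_Q$ be the sign of the member containing $Q$. Khinchin's inequality shows that $L_p\subset W_{p,2}^{\cQ}$ for all $1<p<\infty$. The opposite inclusions follow from \eqref{dual}.
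\end{proof}

\section{Inequalities for Fourier series at all scales}
This section contains the proof of Theorem \ref{thm-series}. Since (2) clearly implies (1), we show that finite rank is sufficient for (2) and necessary for (1).

\subsection{Sufficiency}
It is enough to treat $p=2s$ with an integer $s\geqslant2$. In this subsection, implicit constants depend only on $n$ and $s$. For a finite set $E\subset\Z^n$, put
\begin{equation*}
K=\sup_{k\geqslant0}\Lambda_{2s}(\pi_kE),\qquad K'=\sup_{\delta\in\Z^n\setminus\{0\}}\Lambda_{2s}\big(E\cap(E-\delta)\big),
\end{equation*}
where $\Lambda_{2s}(\emptyset)=0$. Note that $\pi_0E=E$.

\begin{proposition}[Key estimate]\label{prop-key}
For each $\epsilon>0$ there is $C_\epsilon=C(n,s,\epsilon)$ such that, for every finite $E\subset\Z^n$,
\begin{equation*}
\Lambda_{2s}(E)\leqslant\epsilon K+C_\epsilon(1+K').
\end{equation*}
\end{proposition}

We prepare the proof with two lemmas. A \emph{$k$-cell} is a fiber of $\pi_k:\Z^n\to\Z^n$. The first lemma treats coefficients which are constant on their support in each $k$-cell. Its point is that the power of $L$ in front of $K$ is smaller than $1/2$.

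\begin{lemma}\label{lem-flat}
Let $k\geqslant0$ and $L\geqslant1$, and let $A\subset E$ have at most $L$ points in each $k$-cell. Let $b\geqslant0$ be supported in $\pi_kA$, and put $a=\chi_A\cdot(b\circ\pi_k)$. Then
\begin{equation*}
\|a\|_*\lesssim\big(L^{\frac12-\frac1{2s}}K+L^{\frac{s+3}2}K'\big)\|b\|_2.
\end{equation*}
\end{lemma}
\begin{proof}
Normalize $\|b\|_2=1$, so that $\|b\|_*\leqslant K$ and $\|a\|_2^2\leqslant L$. Write $\pi=\pi_k$, and put $\tau_j=1$ for $j\leqslant s$ and $\tau_j=-1$ for $s<j\leqslant2s$. A \emph{relation} is a tuple $x\in A^{2s}$ with $\sum_j\tau_jx_j=0$. Its \emph{shadow} is $y=(\pi x_1,\dots,\pi x_{2s})$. The \emph{weight} of both is $\prod_ja(x_j)=\prod_jb(y_j)$. The total weight of the relations is $\|a\|_*^{2s}$. Every shadow satisfies $|\sum_j\tau_jy_j|_\infty\leqslant2s$, so Lemma \ref{lem-count} gives
\begin{equation}\label{shadow}
\sum_{y\text{ is a shadow}}\ \prod_jb(y_j)\lesssim K^{2s}.
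\end{equation}

Let $I\subset\{1,\dots,2s\}$ have $s$ elements, and put $v_I(x)=\sum_{j\in I}\tau_jx_j$. For $u,v\in\Z^n$ define
\begin{equation*}
r_I(v)=\sum_{v_I(x)=v}\ \prod_{j\in I}a(x_j),\qquad R_I(u)=\sum_{|v_I(y)-u|_\infty\leqslant2s}\ \prod_{j\in I}b(y_j),
\end{equation*}
where the sums run over tuples indexed by $I$. The set $I$ carries as many plus signs as its complement $I^c$ carries minus signs. Together with Plancherel's theorem, this gives
\begin{equation}\label{half}
r_{I^c}(-v)=r_I(v),\qquad\|r_I\|_2=\|a\|_*^s.
\end{equation}
If $\pi v_I(x)=u$ and $y_j=\pi x_j$, then $|v_I(y)-u|_\infty\leqslant s+1\leqslant2s$. Each $(y_j)_{j\in I}$ has at most $L^s$ preimages in $A^I$. This proves the first of the bounds
\begin{equation}\label{coarse}
\sum_{\pi v=u}r_I(v)\leqslant L^sR_I(u),\qquad\sum_uR_I(u)^2\lesssim K^{2s},
\end{equation}
and the second follows from Lemma \ref{lem-count}.

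Call $v$ \emph{$I$-popular} if $r_I(v)>L^{-1}R_I(\pi v)$. By \eqref{coarse},
\begin{equation}\label{few}
\text{each $k$-cell contains at most $L^{s+1}$ $I$-popular points.}
\end{equation}
Call a relation $x$ \emph{popular} if $v_I(x)$ is $I$-popular for every $I$ with $s$ elements. Call a popular relation \emph{isolated} if no other popular relation has the same shadow and the same first $s-1$ entries. We estimate three classes of relations.

\medskip
\textbf{(i). Relations which are not popular.} By \eqref{half} and \eqref{coarse}, the relations for which $v_I(x)$ is not $I$-popular have total weight
\begin{equation*}
\sum_{v\text{ not $I$-popular}}r_I(v)^2\leqslant L^{-1}\sum_uR_I(u)\sum_{\pi v=u}r_I(v)\lesssim L^{s-1}K^{2s}.
\end{equation*}
Summing over $I$ changes only the constant.

\medskip
\textbf{(ii). Isolated relations.} A shadow belongs to at most $L^{s-1}$ isolated relations. By \eqref{shadow}, their total weight is $\lesssim L^{s-1}K^{2s}$.

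\medskip
\textbf{(iii). The remaining relations.} Let $x\neq x'$ be popular relations with the same shadow and the same first $s-1$ entries. Choose $j\geqslant s$ with $\delta=x_j'-x_j\neq0$, and put $I=I(j)=\{1,\dots,s-1,j\}$. Then $x_j$ belongs to
\begin{equation*}
A_\delta=\{z\in A:\ z+\delta\in A,\ \pi(z+\delta)=\pi z\}\subset E\cap(E-\delta).
\end{equation*}
Moreover $v_I(x')=v_I(x)+\tau_j\delta$. Hence $\delta\in D_j(v_I(x))$, where
\begin{equation*}
D_j(v)=\{\delta\neq0:\ |\delta|_\infty<2^k,\ v+\tau_j\delta\text{ is $I$-popular}\}.
\end{equation*}
By \eqref{few}, $|D_j(v)|\leqslant3^nL^{s+1}$. Define $r_{I,\delta}$ like $r_I$, but with $x_j$ restricted to $A_\delta$. By \eqref{half} and the Cauchy--Schwarz inequality, the relations which admit this index $j$ have total weight at most
\begin{equation*}
\sum_vr_I(v)\sum_{\delta\in D_j(v)}r_{I,\delta}(v)\lesssim L^{\frac{s+1}2}\|a\|_*^s\Big(\sum_{\delta\neq0}\|r_{I,\delta}\|_2^2\Big)^{1/2}.
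\end{equation*}
Plancherel's theorem and H\"older's inequality give
\begin{equation*}
\|r_{I,\delta}\|_2\leqslant\|a\chi_{A_\delta}\|_*\|a\|_*^{s-1}\leqslant K'\|a\chi_{A_\delta}\|_2\|a\|_*^{s-1}.
\end{equation*}
A point lies in at most $L$ of the sets $A_\delta$, so $\sum_\delta\|a\chi_{A_\delta}\|_2^2\leqslant L^2$. We then sum over $j$.

\medskip
The three classes together give
\begin{equation*}
\|a\|_*^{2s}\lesssim L^{s-1}K^{2s}+L^{\frac{s+3}2}K'\|a\|_*^{2s-1},
\end{equation*}
which implies the lemma.
\end{proof}

We now allow general coefficients. Fix $a\geqslant0$ supported in $E$ with $\|a\|_2=1$. List the points of $E$, once and for all, in an order along which $a$ is nonincreasing. Let $\nu_k(x)\geqslant1$ be the position of $x$, in this order, among the points of $E$ in its $k$-cell. Then $\nu_0(x)=1$, the sequence $\nu_k(x)$ is nondecreasing in $k$, and
\begin{equation}\label{small}
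a(x)^2\leqslant1/\nu_k(x).
\end{equation}

\begin{lemma}\label{lem-mixed}
Let $k\geqslant0$, and let $L=2^{l_0}$ with an integer $l_0\geqslant1$. Let $0\leqslant h\leqslant a$ be supported where $\nu_k\geqslant L$. Let $0\leqslant c\leqslant a$, and suppose that the support of $c$ has at most $2^nL$ points in each $k$-cell. Then
\begin{equation*}
\|\check h\,\check c^{\,s-1}\|_{L_2(\T^n)}\lesssim\big(L^{-\frac1{2s}}K+C_LK'\big)K^{s-1},
\end{equation*}
where $C_L$ depends only on $n$, $s$ and $L$.
\end{lemma}
\begin{proof}
For $i\geqslant1$ put $A_i=\{x\in E:2^i\leqslant\nu_k(x)<2^{i+1}\}$ and $A_{i,y}=A_i\cap\pi_k^{-1}(y)$, so that $|A_{i,y}|\leqslant2^i$. Let $b_i(y)$ be the maximum of $a$ on $A_{i,y}$, or zero if this set is empty. Put
\begin{equation*}
a_i=\chi_{A_i}\cdot(b_i\circ\pi_k),\qquad\beta_i=2^{i/2}\|b_i\|_2.
\end{equation*}
If $A_{i,y}\neq\emptyset$, then $a\geqslant b_i(y)$ at the $2^{i-1}$ points of that cell with $2^{i-1}<\nu_k\leqslant2^i$. Therefore
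\begin{equation}\label{beta}
\sum_i\|a_i\|_2^2\leqslant\sum_i\beta_i^2\leqslant2.
\end{equation}
Let $l>l_0$ be an integer to be chosen. We have $h\leqslant\sum_{l_0\leqslant i<l}a_i+g$, where $g=\sum_{i\geqslant l}a_i$. All coefficients are nonnegative, so replacing $h$ by this majorant can only increase the norm to be estimated. Since $\|c\|_*\leqslant K$, H\"older's inequality and Lemma \ref{lem-flat} give
\begin{equation}\label{middle}
\sum_{l_0\leqslant i<l}\|\check a_i\,\check c^{\,s-1}\|_{L_2}\lesssim\big(L^{-\frac1{2s}}K+2^{l(s+2)/2}K'\big)K^{s-1}.
\end{equation}

It remains to estimate
\begin{equation}\label{pairs}
\|\check g\,\check c^{\,s-1}\|_{L_2}^2=\sum_{x,x'}g(x)g(x')w(x-x'),
\end{equation}
where $w(z)$ is the sum of $\prod_jc(x_j)$ over all solutions of
\begin{equation*}
x_1+\dots+x_{s-1}-x_s-\dots-x_{2s-2}=z.
\end{equation*}
For $i\geqslant l$, arrange each $A_{i,y}$ in lexicographic order and cut it into at most $2^{i-l}$ \emph{blocks}, each consisting of at most $2^l$ consecutive points. For $\delta\neq0$, let $B_\delta$ be the set of $x$ such that $x$ and $x+\delta$ lie in the same block. Call a pair $(x,x')$ \emph{movable} if $x,x'\in B_\delta$ for some $\delta\neq0$.

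We have $B_\delta\subset E\cap(E-\delta)$, and a point lies in at most $2^l$ of these sets. So the movable pairs contribute to \eqref{pairs} at most
\begin{equation}\label{movable}
\sum_{\delta\neq0}\|g\chi_{B_\delta}\|_*^2\|c\|_*^{2s-2}\leqslant(K')^2K^{2s-2}\sum_{\delta\neq0}\|g\chi_{B_\delta}\|_2^2\leqslant2^{l+1}(K')^2K^{2s-2}.
\end{equation}

Next fix $i,i'\geqslant l$ and $y,y',z$, and consider the pairs in $A_{i,y}\times A_{i',y'}$ with $x-x'=z$. There are at most $2^{i\wedge i'}$ of them. As $x$ increases lexicographically, so does $x'$. Hence these pairs occupy at most $2^{i-l}+2^{i'-l}$ pairs of blocks. If two of them occupy the same pair of blocks, both are movable. So the number of those which are not movable is at most
\begin{equation*}
\big(2^{i\wedge i'}\big)^{2/3}\big(2^{(i\vee i')+1-l}\big)^{1/3}\leqslant2^{1-l/3}\,2^{(i+i')/2}\,2^{-|i-i'|/6}.
\end{equation*}
There are no such pairs unless $|y-y'-2^{-k}z|_\infty\leqslant1$. Put $\tilde c(y)=\sum_{\pi_kx=y}c(x)$. This function is supported in $\pi_kE$, and $\|\tilde c\|_2^2\leqslant2^nL$. Applying $\pi_k$ to the variables in the definition of $w$ and using Lemma \ref{lem-count}, we find
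\begin{align*}
\sum_{\substack{y,y',z\\|y-y'-2^{-k}z|_\infty\leqslant1}}b_i(y)b_{i'}(y')w(z)&\lesssim\|b_i\|_*\|b_{i'}\|_*\|\tilde c\|_*^{2s-2}\\
&\lesssim L^{s-1}K^{2s}\|b_i\|_2\|b_{i'}\|_2.
\end{align*}
By \eqref{beta}, the pairs which are not movable therefore contribute to \eqref{pairs} at most a constant times
\begin{equation}\label{rigid}
2^{-l/3}L^{s-1}K^{2s}\sum_{i,i'}2^{-|i-i'|/6}\beta_i\beta_{i'}\lesssim2^{-l/3}L^{s-1}K^{2s}.
\end{equation}
Take $l=3sl_0$, so that $2^{-l/3}L^{s-1}=L^{-1}$. The lemma follows from \eqref{middle}, \eqref{movable} and \eqref{rigid}.
\end{proof}

The scale at which $\nu_k(x)$ becomes large depends on $x$. To deal with this, we cut $E$ into a bounded number of pieces of small mass, in the spirit of Christ and Kiselev \cite{CK}.

\begin{proof}[Proof of Proposition \ref{prop-key}]
It suffices to bound $\|a\|_*$ for $a$ as above. Let $N\geqslant2$ be an integer, and let $L\geqslant N$ be a power of two. For $x\in E$, let $k(x)\geqslant1$ be the least $k$ with $\nu_k(x)\geqslant L$, or $\infty$ if there is none. For large $k$ the set $E$ meets at most $2^n$ $k$-cells, so at most $2^nL$ points have $k(x)=\infty$. All other points satisfy $a(x)^2\leqslant1/N$, by \eqref{small}.

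List the points with $k(x)<\infty$ so that $k(x)$ is nondecreasing. Cut this list into consecutive groups, closing a group as soon as the sum of $a^2$ over it reaches $1/N$. We obtain groups $G_1,\dots,G_J$, $0\leqslant J\leqslant N+1$, such that $h_j=a\chi_{G_j}$ satisfies $\|h_j\|_2^2\leqslant2/N$. Put
\begin{equation*}
c_0=a,\qquad c_j=a-h_1-\dots-h_j,\qquad k_j=\max_{x\in G_j}k(x).
\end{equation*}
On $G_j$ we have $\nu_{k_j}\geqslant L$. On the support of $c_j$ we have $k(x)\geqslant k_j$, and so $\nu_{k_j-1}<L$. Hence this support has at most $2^nL$ points in each $k_j$-cell, and Lemma \ref{lem-mixed} applies to $h_j$ and $c_j$ with $k=k_j$.

Since $c_{j-1}=c_j+h_j$,
\begin{equation*}
|\check c_{j-1}|^{2s}\leqslant|\check c_j|^{2s}+C\big(|\check h_j||\check c_j|^{2s-1}+|\check h_j|^{2s}\big).
\end{equation*}
Integration and the Cauchy--Schwarz inequality give
\begin{align*}
\|c_{j-1}\|_*^{2s}-\|c_j\|_*^{2s}&\lesssim K^s\|\check h_j\check c_j^{\,s-1}\|_{L_2}+N^{-s}K^{2s}\\
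&\lesssim\big(L^{-\frac1{2s}}+N^{-s}\big)K^{2s}+C_LK'K^{2s-1}.
\end{align*}
Also $\|c_J\|_*\leqslant\|c_J\|_{l_1}\leqslant(2^nL)^{1/2}$. Summing over $j$, we obtain
\begin{equation*}
\|a\|_*^{2s}\lesssim L^s+\big(NL^{-\frac1{2s}}+N^{1-s}\big)K^{2s}+NC_LK'K^{2s-1}.
\end{equation*}
As $s\geqslant2$, the coefficient of $K^{2s}$ becomes as small as we wish if we choose first $N$ and then $L$ large. Young's inequality, applied to the last term, completes the proof.
\end{proof}

\textbf{Proof of $(3)\Rightarrow(2)$.} Suppose that no $\pi_j\Xi$ contains an $m$-parallelepiped. Fix $j$ and a finite set $E_0\subset\pi_j\Xi$. For $k\geqslant0$ we have $\pi_kE_0\subset\pi_{j+k}\Xi$. For $0\leqslant t\leqslant m$, let $\mathcal E_t$ be the family of all $E\subset\Z^n$ such that
\begin{equation*}
E+\{0,\delta_1\}+\dots+\{0,\delta_t\}\subset\pi_kE_0
\end{equation*}
for some $k\geqslant0$ and some nonzero $\delta_1,\dots,\delta_t\in\Z^n$. Put $K_t=\sup_{E\in\mathcal E_t}\Lambda_{2s}(E)$. Then $K_0\leqslant|E_0|^{1/2}<\infty$. Moreover $K_m=0$, because $\mathcal E_m$ contains only the empty set.

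If $E\in\mathcal E_t$ with $t<m$, then $\pi_kE\in\mathcal E_0$ for all $k\geqslant0$, and $E\cap(E-\delta)\in\mathcal E_{t+1}$ for all $\delta\neq0$. Proposition \ref{prop-key} gives
\begin{equation}\label{recursion}
K_t\leqslant\epsilon K_0+C_\epsilon(1+K_{t+1})\qquad(\epsilon>0).
\end{equation}
We claim that $K_t\leqslant\epsilon K_0+C(n,s,m,\epsilon)$ for all $t$ and all $\epsilon>0$. This is clear for $t=m$. To pass from $t+1$ to $t$, use \eqref{recursion} with $\epsilon/2$, and the claim for $t+1$ with $\epsilon/(2C_{\epsilon/2})$. Taking $t=0$ and $\epsilon=1/2$, we conclude that
\begin{equation*}
\Lambda_{2s}(E_0)\leqslant K_0\leqslant C(n,s,m).
\end{equation*}
Since $j$ and $E_0$ are arbitrary, (2) and the last assertion of Theorem \ref{thm-series} follow.\qed

\subsection{Necessity}
Assume (1). By H\"older's inequality, $\|T\|_{L_2}\leqslant B\|T\|_{L_1}$ for all trigonometric polynomials $T$ with frequencies in $\pi_j\Xi$, where $B$ is independent of $j$. Suppose that $\Xi$ does not have finite rank. By Lemma \ref{lem-extract}, for every $m$ some $\pi_j\Xi$ contains an $m$-parallelepiped satisfying \eqref{dissociate}. Take
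\begin{equation*}
T(t)=e(x_0\cdot t)\prod_{i=1}^m(1+e(v_i\cdot t)),
\end{equation*}
so that $\|T\|_{L_2}=2^{m/2}$. With $u=\cos2\pi\theta$ we have
\begin{equation*}
2^{-1/2}|1+e(\theta)|=\sqrt{1+u}\leqslant1+\frac u2-\frac{u^2}{12}.
\end{equation*}
The right side is a trigonometric polynomial in $\theta$ of degree two, with mean $23/24$. By \eqref{dissociate}, $\|T\|_{L_1}\leqslant(23/24)^m2^{m/2}$. This is impossible for large $m$.\qed

\section{Inclusion relations between $W_{p,q}^{\cQ}$ and $L_p$}
We prove Theorems \ref{thm-main} and \ref{thm-incl} together.

\subsection{Sufficiency}
Let $\cQ$ have finite rank. By Proposition \ref{prop-discrete}, $\Xi=\Xi_{\cQ}$ has finite rank, and this is all that we use below. By Theorem \ref{thm-series}, $\sup_j\Lambda_r(\pi_j\Xi)<\infty$ for all $2<r<\infty$.

In case (b), apply Proposition \ref{prop-local} with $\mathcal R=\cQ$. In case (a) we may assume that $\Xi\neq\emptyset$, and we apply it with $\mathcal R$ the Whitney decomposition of $\R\setminus\Xi$. In both cases $W_{p,2}^{\cQ}=L_p$ for all $1<p<\infty$. This is the implication $(3)\Rightarrow(2)$ of Theorem \ref{thm-main}. The inclusions asserted in Theorem \ref{thm-incl}(1) follow from the monotonicity of the $l_q$ norms.

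\subsection{Necessity}
Suppose that $\cQ$ is infinite and $W_{p,q}^{\cQ}\subset L_p$. Choose $v_1,\dots,v_m$, independent over $\mathbb Q$, in the interiors of different members of $\cQ$. Use Lemma \ref{lem-test} with $x_0=0$ and $H(t)=\sum_ie(t_i)$. For small $\eta$ we have $\|f_\eta\|_{W_{p,q}^{\cQ}}=m^{1/q}$, while $\|H\|_{L_p}\sim m^{1/2}$ by Khinchin's inequality. Hence $q\leqslant2$.

Suppose in addition that $\cQ$ does not have finite rank. For every $m$ it splits an $m$-parallelepiped. This property is stable under small changes of the edges, so we may take the edges independent over $\mathbb Q$. Use Lemma \ref{lem-test} with $H(t)=\prod_i(1+e(t_i))$. For small $\eta$ we have $\|f_\eta\|_{W_{p,q}^{\cQ}}=2^{m/q}$, while $\|H\|_{L_p}=2^{m\sigma(p)}$. Letting $m\to\infty$ gives $1/q\geqslant\sigma(p)$.

The conditions for $L_p\subset W_{p,q}^{\cQ}$ follow from these and \eqref{dual}. This completes the proof of Theorem \ref{thm-incl}.

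Finally, assume (1) of Theorem \ref{thm-main}. By \eqref{dual}, $W_{r,2}^{\cQ}\subset L_r$ for $r=p\vee p'>2$. Since $\sigma(r)>1/2$, Theorem \ref{thm-incl}(2) shows that $\cQ$ has finite rank if it is infinite, and finite decompositions always have finite rank. The implication $(2)\Rightarrow(1)$ is trivial, so Theorem \ref{thm-main} is proved.\qed

\section{Multipliers and the thickness of Littlewood--Paley sets}

\textbf{Proof of Corollary \ref{cor-mult}.} Let $E$ have finite rank, and let $\cQ$ be the Whitney decomposition of $\R^n\setminus E$. By Theorem \ref{thm-series} and Proposition \ref{prop-local}, $W_{p,2}^{\cQ}=L_p$. Let $\psi_Q$ be translates and dilates of a fixed bump function, equal to $1$ on $Q$ and supported in $\frac98Q$. For $\mu\in\mathfrak M(E)$, integration by parts gives
\begin{equation*}
|\mathscr F^{-1}(\mu\psi_Q)(x)|\lesssim\ell(Q)^n(1+\ell(Q)|x|)^{-n-1}.
\end{equation*}
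Hence $|S_Q\mu(D)f|\lesssim\cM(S_Qf)$. Since $\cM$ is bounded on $L_p(l_2)$ \cite{FS}, $\mu(D)$ is bounded on $L_p$.

For the converse we may assume $p<2$, by duality. By the closed graph theorem, the multiplier norm is bounded on bounded subsets of the Fr\'echet space $\mathfrak M(E)$. Suppose that $E$ does not have finite rank. By Lemma \ref{lem-extract}, for every $m$ some $\pi_jE$ contains a proper $m$-parallelepiped whose points are more than $4\sqrt n$ apart. Dilate it by $2^j$ and perturb it slightly. We obtain a parallelepiped $P\subset\R^n\setminus E$, with edges independent over $\mathbb Q$, whose points are more than $4\sqrt n\,2^j$ apart and lie within $2\sqrt n\,2^j$ of $E$.

Let $\psi$ be smooth, supported in $B(0,1/2)$ and equal to $1$ near the origin. The functions
\begin{equation*}
\mu_\omega(\xi)=\sum_{z\in P}\omega_z\,\psi\Big(\frac{\xi-z}{\dist(z,E)}\Big),\qquad\omega_z=\pm1,
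\end{equation*}
have summands with disjoint supports. So they lie in a bounded subset of $\mathfrak M(E)$ which does not depend on $m$. Apply them to the function $f_\eta$ of Lemma \ref{lem-test} with $H(t)=\prod_i(1+e(t_i))$, average over the signs, and let $\eta\to0$. This gives $2^{m/2}\lesssim2^{m\sigma(p)}$ for all $m$, which contradicts $\sigma(p)<1/2$.\qed

\medskip
\textbf{Proof of Corollary \ref{cor-dim}(1).} By Theorem \ref{thm-main} and Proposition \ref{prop-discrete}, $E$ has finite rank. Let $A\subset\pi_jE$ lie in an interval of length $N\geqslant1$. Then $|\sum_{x\in A}e(xt)|\geqslant|A|/2$ for $|t|\leqslant1/(6N)$. Theorem \ref{thm-series} gives $|A|N^{-1/r}\leqslant C_r|A|^{1/2}$, that is, $|A|\leqslant C_r^2N^{2/r}$. Take $2^j\sim\rho$, $N\sim R/\rho$ and $r$ large.\qed

\medskip
\textbf{Proof of Corollary \ref{cor-dim}(2).} Consider
\begin{equation*}
E=\Big\{\sum_{t=1}^\infty\sum_{i=1}^tx_ix_t\,4^{-t(t-1)/2-i}:\ x_1,x_2,\ldots\in\{0,1\}\Big\}.
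\end{equation*}
This is a compact null set, whose points have digits $0$ and $1$ in base $4$. For $d\geqslant0$, the elements of $\pi_{-2d}E$ record the first $d$ digits. Also $\pi_{-2d-1}E=2\pi_{-2d}E$, and $\pi_jE=\{0\}$ for $j\geqslant0$.

Let $t$ be the largest integer with $t(t+1)/2\leqslant d$. An element $z\in\pi_{-2d}E$ determines the vector $x(z)=(x_1,\dots,x_t)$, and each vector arises from at most two elements. Suppose that $z_1+z_2=z_3+z_4$, and write $x^i=x(z_i)$. There are no carries in these sums, so
\begin{equation*}
x^1\otimes x^1+x^2\otimes x^2=x^3\otimes x^3+x^4\otimes x^4.
\end{equation*}
The diagonal entries give $x^1+x^2=x^3+x^4$. The whole identity then gives $x^1-x^2=\pm(x^3-x^4)$, and so $\{x^1,x^2\}=\{x^3,x^4\}$. All pairs of opposite vertices of a parallelepiped have the same sum. Hence a parallelepiped in $\pi_{-2d}E$ has at most four points, and $E$ has finite rank by Lemma \ref{lem-extract}. By Subsection 5.1, $E$ has $\mathrm{LP}(p)$ for all $1<p<\infty$. Finally, $\pi_{-t(t+1)}E$ has $2^t$ elements, so at least $2^{t-1}$ intervals of length $2^{-t(t+1)}$ are needed to cover $E$.\qed

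\end{document}
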